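# MDS codes with linear-size encoders and erasure decoders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear-time erasure codes that approach the Singleton bound have been known since 1995. We construct codes that meet it exactly. For all k < n and all symbol lengths b ≥ poly(n), there is an [n,k] MDS code on b-bit symbols whose encoder and erasure decoder are Boolean circuits of size O(nb). The constant is absolute, and one decoding circuit handles every erasure pattern. As a consequence, ideal threshold secret sharing of long secrets has constant computational overhead.

## 1. Introduction

An *[n,k] MDS code on b-bit symbols* is an F₂-linear subspace of (F₂ᵇ)ⁿ whose projection onto any k symbols is a bijection. Put r = n−k. Can such a code be encoded and decoded with a constant number of bit operations per codeword bit, for all n and k?

### Previous work

**Exact MDS codes.** Reed–Solomon codes can be encoded and erasure-decoded with O(n log n) field operations [LCH]. This algorithm spends at least of order log n bit operations per bit. Classical array codes use O(r) XORs per bit [BR]. Fast syndrome algorithms reduce this to about log₂ r at high rate [Y].

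**Near-MDS codes.** Alon, Edmonds and Luby [AEL] achieve linear time when the decoder receives 1+ε times the message length. Guruswami and Indyk [GI] extend this to errors. The cost per bit grows as ε → 0. Pfister, Sason and Urbanke [PSU] obtain a cost independent of ε for random erasures, still with a positive gap. The linear-time secret sharing schemes of [DI, CDDFS] likewise have a gap between their privacy and reconstruction thresholds.

**Encoding alone.** Superconcentrators give MDS encoders with O(n) operations over exponentially large fields [V, DL, L]. Reconstruction in [L] is by matrix inversion. XOR counts of MDS matrices are studied in [DuL, B]. I claim no novelty for the encoding bound on its own.

To my knowledge, constant cost per bit for decoding was not known for any MDS family with k and r both unbounded. This is so at any symbol length, even with a separate circuit for each erasure pattern.

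### Results

Circuits have fan-in two, and all implied constants are absolute.

**Theorem 1.** There is a constant C such that, for all 1 ≤ k < n and b ≥ n^C, some [n,k] MDS code on b-bit symbols has:

1. a systematic encoder with at most Cnb XOR gates;
2. a single Boolean circuit with at most Cnb gates that takes any k-set S ⊂ [n], and a codeword with the symbols outside S erased, and outputs the codeword.

A randomized polynomial-time algorithm constructs these circuits with probability at least 1−2⁻ⁿ.

The decoder depends on all nb data inputs, so its size is optimal up to a constant.

**Theorem 2.** For all 1 ≤ k < n there is an explicit [n,k] MDS code with b = 2^{O(n)} such that, for each k-set S, a circuit of O(nb) XOR gates computes the codeword from its symbols in S.

**Corollary 3.**

(a) For 1 ≤ t ≤ n and b ≥ (n+1)^C, there is a perfect t-out-of-n secret sharing scheme with b-bit secrets and b-bit shares whose sharing and reconstruction circuits have size O(nb).

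(b) For all 1 ≤ k < n and some b = 2ⁿ·poly(n), there is an [n,k] MDS code with circuits of size O(nb) for encoding and for correcting ⌊(n−k)/2⌋ symbol errors.

These results are asymptotic. The constant C is large, and the symbols are much longer than those of the near-MDS codes above.

### Method

The starting point is the permute-and-add framework of Natarajan and Joy [NJ]. They carry data in an ideal of a group algebra, so that multiplication by a group element is a permutation and costs no gates. A coefficient may then be changed by anything that annihilates the data.

We apply this idea to decoding. A decoder must solve a sparse linear system whose dependencies contain cycles, and shifts break those cycles at no cost. Section 3 does this directly in an ideal of a cyclic group algebra. Section 4 uses it to turn an evaluation order that depends on the erasure pattern into one fixed circuit. Section 5 builds an approximate code with a suitable evaluation order, and Sections 6 and 7 make it exactly MDS.

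Related uses of shifts are zigzag decoding [SG] and retiming [LS]. Section 5 builds on polar codes [A], whose recursion is also pruned in [WD].

## 2. Tools

Besides Hoeffding's inequality and the Schwartz–Zippel lemma, we use three published results. The objects in each can be constructed in polynomial time.

**Concentrators [V, GG].** For a ≥ a′ there is an acyclic graph with a sources (inputs), a′ sinks (outputs) and O(a) edges, in which any set of at most a′ inputs has vertex-disjoint paths to outputs.

Switching on these paths moves the chosen values to distinct outputs, in some order. A reversed copy using the same paths puts them back.

**Good codes [S].** There is γ > 0 such that, for every M, some linear map F₂^M → F₂^{O(M)} with O(M) XOR gates sends every nonzero vector to a vector of weight at least γM.

**Rectangular matrix multiplication [LR; see also HP].** For every δ > 0 there is an integer κ such that an a×a matrix and an a×a^κ matrix over F₂ can be multiplied by a bilinear circuit of size O_δ(a^{κ+1+δ}). We use this for one absolute value of δ.

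A *programmable circuit* is an acyclic circuit of XOR gates and switches. A switch is the AND of a data wire with a control bit. Fixing the controls leaves an XOR circuit. A bilinear matrix multiplication circuit is programmable, with the linear forms in the left matrix as controls.

## 3. The explicit code: proof of Theorem 2

Take a concentrator with n inputs, r outputs and ℓ = O(n) edges, none parallel. Give its edges the distinct weights w = 1, 2, 4, …, 2^{ℓ−1}, and put W = 2^ℓ.

Let p be the least prime p ≥ nW² modulo which 2 has order at least W. Fewer than W² primes divide ∏_{1≤i<W}(2ⁱ−1), so p = 2^{O(n)}.

Let 𝓡 = F₂[z]/(z^p−1), and let 𝓜 be its even-weight ideal. Then

𝓡 = 𝓜 ⊕ Ann(𝓜), where Ann(𝓜) = {0, 1+z+…+z^{p−1}}.

Every irreducible factor of 1+z+…+z^{p−1} has degree at least W. Hence every nonzero polynomial of degree below W acts invertibly on 𝓜. We store an element of 𝓜 in b = p−1 bits by dropping its parity bit.

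Put a variable x_v ∈ 𝓜 at every non-output vertex, and set x_v = 0 at the outputs. At every non-input vertex impose

x_v = Σ_{u→v} z^{w(u→v)} x_u.

The code consists of the input values of the solutions.

**The code is MDS.** Fix the values at k inputs. The other r inputs and the internal vertices are the unknowns of a square system with O(n) monomial entries.

Disjoint paths from those r inputs to the outputs give a perfect matching of equations to unknowns. Match each non-input vertex on a path to its predecessor, and every other internal vertex to itself.

A perfect matching is determined by the graph edges it uses, so distinct matchings have distinct total weights, all below W. The determinant is therefore a nonzero polynomial of degree below W, and the solution over 𝓜 exists and is unique.

**Decoding.** Take the matching of minimum weight, and solve each equation for its matched unknown:

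x_v = s_v + Σ_u z^{d(u,v)} x_u.

Here the s_v are known, and each d(u,v) is a difference of two exponents in one equation. Regard d(u,v) as the length of an arc u → v. Every directed cycle has positive length, since its length is the increase in weight obtained by switching the matching along it.

Let π(v) be the least length of a path ending at v, allowing the empty path. Then −W < π(v) ≤ 0. Use z^{−π(v)}x_v as the new unknowns. The exponents become d(u,v)+π(u)−π(v), which lie in [0,2W). The arcs with exponent zero form an acyclic graph.

Suppose we are given a guess σ for the last 2W bits of every unknown. We can then compute bits 0, 1, …, p−1 of all unknowns in order, using σ wherever a shift wraps around. This takes O(np) XORs. The last 2W bits so computed have the form Φσ+τ, where the matrix Φ does not depend on the data. Solutions over 𝓡 correspond to solutions of (I−Φ)σ = τ, and at least one exists.

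Run the recursion with σ = 0 to find τ. Apply a fixed generalized inverse of I−Φ, using O(n²W²) = O(np) XORs. Then run the recursion again.

The result is a solution over 𝓡. Its 𝓜-component is also a solution, so it is the true one. To extract it, add the all-ones vector to every unknown of odd weight. ∎

## 4. Shifts turn cyclic networks into circuits

A *switched network* is a directed graph, possibly with cycles, with designated input and output nodes. Its size is its number of nodes and wires.

A *setting* chooses a set of active wires and a time t(v) ∈ {0,…,Θ−1} for each node. Every active wire u → v must have positive *delay* t(v)−t(u). Each non-input node computes the XOR of its active incoming wires, so a setting defines a linear map.

A random setting is *predictable* if the inputs and outputs have fixed times and the following holds:

> For every node v and every j ≥ 0, some fixed list of at most 2^{j+2} times contains t(v) with probability at least 1−8^{−j}.

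Put j* = ⌈log₂Θ⌉. For a wire e and j < j*, let D_j(e) be the set of positive delays allowed by the j-th lists of its endpoints. Let D_{j*}(e) = {1,…,Θ−1}. Then |D_j(e)| ≤ 4^{j+2}. The probability that e is active with delay outside D_j(e) is at most 2·8^{−j}.

Call an L-tuple of settings *typical* if, for all e and j < j*, at most 3·8^{−j}L of the settings have e active with delay outside D_j(e).

**Lemma 4.** Let a network of size Z have a predictable random setting, and let 8^{j*} divide L. There is a programmable circuit of size O(ZLΘ) that, for any typical L-tuple, can be programmed to evaluate each of the L linear maps on Θ inputs of its own.

*Proof.* Take L copies of the nodes, and let each carry an element of the group algebra F₂[z]/(z^{2Θ}−1). In a given copy, write the Θ desired values at v as a polynomial f_v of degree below Θ. We make v carry z^{t(v)}f_v. An active wire of delay d must then multiply by z^d. The shifts at inputs and outputs are fixed.

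We implement the L copies of a wire e together. Use levels j = 0,…,j*, where level j has L_j vector-valued lines, with

L₀ = L and L_{j+1} = min(L, 3·8^{−j}L).

A line at level j has one switched branch for each shift in D_j(e), and the branch outputs are added.

Active copies enter at level 0. At level j, those with delay in D_j(e) are shifted. A concentrator passes the others to level j+1, where they fit by typicality. Reversed concentrators return the shifted vectors to their own copies.

This uses O(Σ_j L_j4^j) = O(L) vector additions and switches. The shifts are only wiring, so the total size is O(ZLΘ).

The graph still has cycles. However, none of the vectors being shifted wraps around. So we may replace each cyclic shift by the corresponding shift with zero fill, since the difference annihilates the data.

Every cycle of the vector-level graph passes through a shift by a positive amount. After the replacement, such a shift strictly increases the bit position, and all other operations preserve it. The bit-level circuit is therefore acyclic, whatever the controls. The intended values satisfy all its gate equations, so they are the values it computes. ∎

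## 5. A code for random erasures

**Proposition 5.** Let h ≥ 16 be an integer, η = 2^{−h/5} and 0 < ρ < 1. There are N, Θ ≤ 2^{O(h)}, an integer K with |K−(1−ρ)N| ≤ ηN, and:

- a linear map G₀: F₂^K → F₂^N with O(N) XOR gates;
- a switched network of size O(N), with a setting for each E ⊂ [N] that computes a map P_E: F₂^N → F₂^K ignoring the coordinates in E.

If E contains each coordinate independently with probability ρ, then the setting is predictable, and the expected rank of I−P_E G₀ is at most 2ηN. The setting can be computed from E in time 2^{O(h)}.

### 5.1 Kernels

Write ρ̄ = min(ρ,1−ρ).

A *kernel* of size m is an invertible binary map u = Ax on m coordinates. Given an erased set E of coordinates of x, call u_j *erased* if it is not a linear function of the unerased x_i and u₁,…,u_{j−1}.

By counting dimensions, exactly |E| of the u_j are erased. So if the x_i are erased independently with probability ρ, the erasure probabilities ρ_j of the u_j have average ρ.

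We apply a kernel to each row of an R×m array. A *predictor* is a switched network that has, for each row, inputs x_i and u_j and outputs û_j. These have fixed times, common to all rows, in the order

x, û₁, u₁, û₂, u₂, …, û_m, u_m.

Its setting depends on the erasures and never uses an erased x_i. It *works* for an erasure pattern if û_j = u_j whenever u = Ax and u_j is not erased. All our predictors use poly(Rm) time steps.

Arıkan's kernel [A] is u₁ = x₁+x₂, u₂ = x₂. It has ρ₁ = 2ρ−ρ² and ρ₂ = ρ². It has a predictor of size O(R), with all times fixed, that always works. For ψ(ρ) = √(ρ(1−ρ)), Cauchy–Schwarz gives the standard estimate

(ψ(ρ₁)+ψ(ρ₂))/2 = ψ(ρ)·[√((1−ρ)(2−ρ)) + √(ρ(1+ρ))]/2 ≤ (√3/2)ψ(ρ) ≤ 2^{−1/5}ψ(ρ). (1)

Using only this kernel would cost order h per bit. The next kernel disposes of most coordinates at constant cost.

**Lemma 6.** For integers Δ ≥ 16 and g ≥ 3 there is m ≤ Δ^g with the following property. Whenever ρ̄ ≤ Δ^{−4}, there is a kernel of size m such that:

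1. A⁻¹ has O(m) XOR gates.
2. At most 4m/Δ of the u_j are *vertex coordinates*. The others, called *edge coordinates*, have ρ̄_j ≤ Δ^{−2g}.
3. For R ≥ m independent rows, there is a predictor of size O(Rm) with a predictable setting that works with probability at least 1−exp(−R/(2m²)).

*Proof.* **The graph.** Start with 2Δ^{g−1} isolated vertices. While possible, join two vertices that have degree below Δ and are at distance at least g−1.

At the end, all vertices of degree below Δ lie in one ball of radius g−2, which has at most Δ^{g−1} vertices. So some connected component has ν vertices and m edges with Δν/4 ≤ m ≤ Δ^g. It has maximum degree at most Δ and girth at least g. Number its vertices 1,…,ν, fix a spanning tree, and index x by its edges.

If ρ ≤ Δ^{−4}, let F be the set of erased edges. If 1−ρ ≤ Δ^{−4}, let F be the set of unerased edges. A cycle contains a walk along g distinct edges, and there are at most 2mΔ^{g−1} ≤ Δ^{2g} such walks. Thus

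Pr[F contains a cycle] ≤ Δ^{−2g} ≤ 1/(2m). (2)

We first describe the kernels and handle the rows where F is a forest.

**The case ρ ≤ Δ^{−4}.** The kernel lists first the vertex sums u_v = Σ_{e∋v} x_e for v < ν. It then lists the x_e on edges outside the spanning tree. Stripping leaves from the spanning tree, rooted at ν, inverts this map with O(m) XORs.

Root each component of F, including isolated vertices, at its largest vertex. For each non-root v compute

a_v = u_v + Σ_{unerased e∋v} x_e + Σ_{children v′ of v} a_{v′}.

By induction, a_v is the value of the erased edge from v to its parent. These values and the unerased x_e predict u_v at every root v < ν. They also predict every edge coordinate.

Evaluate the a_v of a component with root v₀ just before û_{v₀}, deepest first. The inputs they need are available, since v < v₀. (If v₀ = ν, then û_ν is the first edge prediction.)

The only unpredicted coordinates are the non-roots. There are |F| = |E| of them, so they are exactly the erased coordinates.

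**The case 1−ρ ≤ Δ^{−4}.** Write x uniquely as

x_{vv′} = y_v + y_{v′} + c_{vv′},

with y₁ = 0 and c = 0 on the spanning tree. The kernel lists first the c_e on edges outside the spanning tree, and then y₂,…,y_ν. The displayed formula computes A⁻¹.

Root each component of F at its smallest vertex. Put a_v = y_v at a root. At a non-root with parent v′, put

a_v = a_{v′} + x_{vv′} + c_{vv′}.

Then a_v = y_v throughout. Evaluate a component, shallowest first, just after its root's value arrives. For root 1, do so just after the last edge coordinate arrives.

This predicts all |F| = m−|E| non-roots in time, so they are exactly the unerased coordinates. In particular, every edge coordinate is erased.

In both cases, claim 2 now follows from (2).

**Size and predictability.** All possible wires above join nodes attached to the same vertex, to adjacent vertices, or to an edge and its endpoint, or to the same edge. So O(m) wires per row suffice for all forests.

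Only the nodes a_v have variable times. The time of a_v is a fixed function of the root and depth of v. In rows with a cycle, give a_v a default time.

The depth exceeds d with probability at most (Δρ̄)^{d+1} ≤ Δ^{−3(d+1)}. There are at most 2Δ^d possible pairs (root, depth) with depth at most d. Given j, choose d with Δ^d ≤ 2^j < Δ^{d+1}. Including the default, we get a list of at most 2^{j+1}+1 times that fails with probability at most 8^{−j}.

**Rows with cycles.** Provide ⌈R/m⌉ spare predictors, in which û_j is wired to every x_i and every earlier u-coordinate. Each has size O(m²) and can handle any pattern.

Connect the rows to the spares by one concentrator for each of the 2m inputs and one reversed concentrator for each of the m outputs. All use the same paths, and all their nodes have fixed times. This adds size O(Rm).

By (2) and Hoeffding's inequality, there are too few spares with probability at most exp(−R/(2m²)). ∎

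### 5.2 The recursion tree

Each node of the tree has an erasure probability and a weight. The root has probability ρ and weight 1. Applying a kernel of size m to a node gives it m children, with probabilities ρ_j. Each child has 1/m of the parent's weight. Initially the root is *open*. Put J = ⌈log₂h⌉.

**Stage I.** Repeat the following round J times. Below every open node, apply 50 levels of Arıkan's kernel. Then apply Lemma 6, with Δ = 16 and g = J, to every resulting node with ρ̄ ≤ 2^{−17} and to none with ρ̄ > 2^{−16}. In between, either choice is allowed. The untreated nodes and the vertex children are the new open nodes. Set the edge children aside.

By (1), the mean of ψ after 50 levels is at most 2^{−11}. An untreated node has ψ > 2^{−9}, so untreated nodes carry at most a quarter of the open weight. Vertex children carry at most another quarter. Thus the open weight at least halves in each round.

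**Stage II.** Every node set aside has ρ̄ ≤ 16^{−2J} ≤ h^{−4}. Apply Lemma 6 to it, with Δ = h and g = ⌈h/log₂h⌉. The edge children have ρ̄ ≤ 2^{−2h} and become leaves. The vertex children have total weight at most 4/h and become open.

**Stage III.** The open weight is now at most 5/h. Below each open node, apply h levels of Arıkan's kernel and make the results leaves.

The total weight of all internal nodes is at most

2·51 + 1 + h·(5/h) = 108. (3)

Call a leaf a *message leaf* if its probability is at most 1/3, and *frozen* if it is at least 2/3. In between, either choice is allowed. Define the *loss* of a leaf with probability ρ′ to be ρ′ for a message leaf and 1−ρ′ for a frozen leaf. It is at most 2 min(ρ′,1−ρ′) ≤ 2ψ(ρ′). By (1),

Σ_{leaves} weight × loss ≤ 2·2^{−2h} + (5/h)η ≤ η. (4)

All choices in the tree require only estimates of probabilities to constant accuracy. They can be made by sampling in time 2^{O(h)}, with failure probability at most 2^{−3·2^h}.

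### 5.3 Proof of Proposition 5

Let m₁ ≤ 16^J and m₂ ≤ h2^h be the two graph kernel sizes. The product of the kernel sizes along any path from the root divides

N₀ = 2^{50J+h} m₁^J m₂ = 2^{O(h)}.

Put N = N₀⁴. A node of weight w holds a vector of length wN. At an internal node, arrange the vector in rows, apply the kernel to each row, and give column j to child j. Distinct rows have independent erasures. So at every node the erasures are independent, with that node's probability.

**Encoder.** Put the message in the message leaves and zeros in the frozen leaves. Apply the inverse kernels up to the root. By (3) this takes O(N) XORs. The weighted mean of the leaf probabilities is ρ, so (4) gives |K−(1−ρ)N| ≤ ηN.

**Decoder.** At an internal node, for j = 1,…,m in order, predict column j, call the decoder of child j, and use its answer as u_j. Then return A⁻¹u in each row.

A frozen leaf returns zeros. A message leaf returns its input with the erased positions set to zero. The values returned by message leaves are the outputs of the network.

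By (3) the network has size O(N). Inserting a child's computation between û_j and u_j relabels times in a fixed way, which preserves predictability. The total number of time steps is poly(N). The settings are found by Gaussian elimination, graph search and maximum flow.

**Rank.** There are fewer than N₀ internal nodes, each with R ≥ N₀³ rows and kernel size at most N₀. So all predictors work except with probability N₀e^{−N₀/2} ≤ η.

Suppose they all work. By induction on the order of the calls, the decoder is correct on every message that vanishes at the erased positions of the message leaves. The rank of I−P_E G₀ is then at most the number of these positions, whose expectation is at most ηN by (4). If some predictor fails, the rank is still at most N. ∎

## 6. Approximate decoding from every k-set

Fix k < n. Put ρ = 1−k/n and h = max(h₀, ⌈log₂n⌉). Here h₀ ≥ 16 is a constant large enough that 54η ≤ min(γ,1). Every quantity bounded by 2^{O(h)} is then polynomial in n.

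Take L copies of the code of Proposition 5. Assign each of their M = NL coordinates independently to a uniformly random one of the n symbols. For a fixed k-set S, erasing the symbols outside S gives independent erasures of probability ρ.

Choose L = 2^{O(h)} to be a sufficiently large multiple of n·8^{j*}, with ηM ≥ n. Put B = M/n. With probability at least 1−2^{−3n}:

- for every S, the L settings are typical;
- for every S, the ranks of I−P_E G₀ in the L copies sum to at most 3ηM;
- every symbol receives at most B+ηM/n coordinates.

Indeed, each condition bounds an average of L independent [0,1]-valued variables, with slack at least min(8^{−j*}, η/n) = 2^{−O(h)}. There are at most 2ⁿ·2^{O(h)} conditions. Hoeffding's inequality and a union bound apply because n ≤ 2^h.

Make every symbol exactly B bits long by padding with zeros or dropping coordinates. The decoder substitutes zero for a dropped coordinate. At most ηM coordinates are dropped.

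Make the message length exactly kB by fixing surplus coordinates to zero or adding ignored ones. This concerns |KL−kB| ≤ ηM coordinates.

We obtain a map G: F₂^{kB} → (F₂^B)ⁿ with O(M) XOR gates. Let G_S be its square submatrix on the symbols in S. For every S we have a kB×kB matrix P_S with

rank(I−P_S G_S) ≤ D, where D = ⌈5ηM⌉. (5)

By Lemma 4, one programmable circuit of size O(MΘ) applies any P_S to Θ vectors. In circuits, a vector on S is stored in all n symbol positions, with zeros outside S.

## 7. Making the code exactly MDS

We add a low-rank term to G so that every G_S becomes invertible. We then correct P_S to the exact inverse.

### 7.1 A linear-size hash

Put d = 8D, so that d ≤ γM. Define a random map U: F₂^M → F₂^d as follows. First apply the good code of Section 2. Discard each resulting bit with probability 1/2, and otherwise add it to a uniformly random output.

The map U has O(M) XOR gates. So does Uᵀ, by reversing the circuit.

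If x ≠ 0, its encoding has weight w ≥ d. Fourier inversion gives

Pr[Ux = 0] = 2^{−d} Σ_{y∈F₂^d} (1−|y|/d)^w ≤ 2^{−d}(1+e^{−1})^d ≤ 2^{−4D}.

Regard messages as elements of F₂^M by padding with zeros. By (5), the kernels of G_S and G_Sᵀ have dimension at most D. Since D ≥ 5n, a union bound shows that U is injective on all these kernels, except with probability 2^{n+1+D−4D} ≤ 2^{−3n}. Fix such a U.

### 7.2 The code

Let 𝕂 be the field with 2^s elements, where s = 4n+⌈log₂M⌉. For a uniformly random Λ ∈ 𝕂^{d×d}, define

Ĝ = G + UᵀΛU : 𝕂^{kB} → (𝕂^B)ⁿ.

We claim that det Ĝ_S is a nonzero polynomial in the entries of Λ.

Let the columns of X and X′ be bases of the kernels of G_S and G_Sᵀ. These kernels have the same dimension c. Both UX and UX′ have rank c, so some Λ₀ satisfies (UX′)ᵀΛ₀(UX) = I_c.

Choose bases in which G_S = diag(I,0), using X and X′ for the last c columns and rows. The lower right block of the perturbation given by Λ₀ is then I_c. Substituting Λ = λΛ₀ gives determinant λ^c plus higher powers of λ. This proves the claim.

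The determinant has degree at most M. By Schwartz–Zippel, all the Ĝ_S are invertible except with probability 2ⁿM/2^s ≤ 2^{−3n}. Then Ĝ generates an MDS code on symbols of Bs bits.

### 7.3 The exact inverse

Fix S and put

Q = I−P_S Ĝ_S and Q′ = I−Ĝ_S P_S.

By (5), Q has rank at most D+d = 9D. Moreover,

Ĝ_S⁻¹−P_S = QĜ_S⁻¹ = Ĝ_S⁻¹Q′.

This matrix therefore has the column space of Q and the row space of Q′. Let 𝒥 index a basis among the columns of Q, and let ℐ index a basis among the rows of Q′. For some square matrix Y of order at most 9D,

Ĝ_S⁻¹ = P_S + Q_{·,𝒥} Y Q′_{ℐ,·}. (6)

To evaluate the second term:

1. Apply Q′.
2. Collect the coordinates in ℐ with a concentrator.
3. Multiply by Y.
4. Send the results to the positions in 𝒥 with a reversed concentrator.
5. Apply Q.

Any reordering by the concentrators is absorbed into Y, which we pad with zeros to order 9D. Applying Ĝ to the result of (6) recovers the codeword.

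The whole computation has a layout independent of S. It consists of O(1) operations of two kinds:

- additions, masks, concentrators and the binary maps G, U, Uᵀ and P_S, all acting separately on the s bit-slices of a vector over 𝕂;
- multiplications by Λ or Y, which are binary matrices of order at most a = 9Ds.

### 7.4 Counting gates

There is an absolute constant c₁ with Ms ≤ 2^{c₁h}. Also a ≤ 54ηMs ≤ Ms. Put δ = 1/(5c₁), so that a^δ ≤ 1/η. Let κ be given by rectangular matrix multiplication for this δ.

Interleave T = Θa^κ codewords, giving symbols of b₀ = BsT = poly(n) bits. All T codewords have the same erasure set.

By Lemma 4, operations of the first kind cost O(MsT) in total. Those of the second kind cost

O(Ta^{1+δ}) = O(T·ηMs·η⁻¹) = O(MsT).

Since MsT = nb₀, we have a programmable decoder of size O(nb₀). Its controls are computed from S by linear algebra, graph search and maximum flow. Hence a Boolean circuit of size poly(n) computes them.

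For general b, write b = qb₀+b′ with b₀ ≤ b′ < 2b₀. Interleave q copies of this code, all sharing one control circuit. On the remaining b′ bits use a Reed–Solomon code over the field with 2^{b′} elements, decoded by Gaussian elimination. The total size is O(nb)+poly(n), which is O(nb) for b ≥ n^C.

Fixing S = {1,…,k} gives a systematic XOR encoder. For the Reed–Solomon part, use its binary generator matrix.

The four random steps are the choice of the tree, the assignment of coordinates, U and Λ. Each takes polynomial time and fails with probability at most 2^{−3n}. This proves Theorem 1. ∎

## 8. Proof of Corollary 3

**(a)** Use the systematic [n+1,t] code of Theorem 1. Put the secret in the first message symbol and uniform randomness in the other t−1. The last n codeword symbols are the shares.

Any t shares determine the codeword. The secret and any t−1 shares also parametrize the code bijectively, so those shares are uniform given the secret.

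**(b)** Interleave many copies, called *blocks*, of the code with b₀-bit symbols. Divide the blocks into n² equal batches. One block can be corrected by trying all k-sets, with 2ⁿ·poly(n) gates.

Maintain a set F of positions known to be corrupted, initially empty. A *trial* on a batch erasure-decodes it from k positions outside F, and compares the result with the received batch outside F.

- If they agree, the result agrees with the true codeword on all uncorrupted positions. There are at least k of these, so it is correct.
- Otherwise, select the first block with a disagreement, correct it by brute force, and add its error positions to F. That block has an error outside F, so F grows.

A trial costs O(nb/n²)+2ⁿ·poly(n) gates. Fewer than n trials can ever fail.

Run one trial on each batch in turn. Use a concentrator to move the failed batches into n slots, filling unused slots with zeros. Run n trials on each slot, and route the results back. One of these n trials succeeds, and later trials on that slot repeat its result.

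There are 2n² trials in all, so the size is O(nb)+2ⁿ·poly(n). This is O(nb) for a suitable b = 2ⁿ·poly(n). ∎

Two questions remain open here: a deterministic construction for Theorem 1, and Corollary 3(b) with polynomial symbol length.
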